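\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem*{structure}{Structure of the article}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Siegel disks and small cycles in finite order]{Siegel disks and small cycles of transcendental functions of finite order}
\author{Claude}
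\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rotation numbers of Siegel disks of transcendental meromorphic functions of finite order with finitely many poles. They are exactly the irrational numbers whose continued fraction denominators satisfy $\log\log q_{j+1}=O(\log q_j)$. For such a function of order $\rho$, and in particular for every transcendental entire function of order $\rho$, we show that $\log q_{j+1}\le q_j^{\max\{1,2\rho\}+o(1)}$, with no hypothesis on the singular values. We also prove that every Cremer cycle of such a function has the small cycles property. The tools are almost invariant quadratic differentials and a quasiconformal surgery adapted to recurrent dynamics.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a transcendental entire or meromorphic function, and write $f^n$ for its iterates. The \emph{Fatou set} of $f$ is the largest open set on which the iterates are defined and form a normal family, and the \emph{Julia set} is its complement. We refer to \cite{Ber93,Mil06} for background.

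Consider a periodic orbit $Z$ with multiplier $\lambda=e^{2\pi i\alpha}$, where $\alpha$ is irrational. If the first return map is conformally conjugate to a rotation near the points of $Z$, then these points are the centers of a cycle of \emph{Siegel disks} with \emph{rotation number} $\alpha$. Otherwise $Z$ lies in the Julia set and is called a \emph{Cremer cycle}. Let $(q_j)$ be the denominators of the continued fraction convergents of $\alpha$. The first case always occurs when $\alpha$ satisfies the \emph{Brjuno condition}
\[
  \sum_j \frac{\log q_{j+1}}{q_j}<\infty .
\]
No local converse is possible, since a rotation is linearizable whatever its angle. Any restriction on the rotation number of a Siegel disk must therefore come from the global nature of $f$. In this paper we find the restriction that is imposed by finite order of growth.

\subsection*{Motivation and statement of results}

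In the Teichm\"uller theory of McMullen and Sullivan \cite{McMS98}, extended to entire functions in \cite{FH09}, the contribution of a Fatou component depends on whether its grand orbit relation is discrete. Evdoridou, Fagella, Geyer and Pardo-Sim\'on \cite{EFGP24} studied this dichotomy in wandering domains. Their examples come from a surgery that realizes prescribed sequences of Blaschke products as internal dynamics, and much more general wandering dynamics has since been realized in \cite{EMR26}. Siegel disks are a basic instance of an indiscrete grand orbit relation. Their internal dynamics is described by one number, so for them the realization problem is arithmetic. We address two questions.
\begin{enumerate}
\item[\textbf{Q1.}] Which rotation numbers are realized by Siegel disks of transcendental functions of finite order?
\item[\textbf{Q2.}] When such a function is not linearizable, is this always witnessed by nearby periodic orbits?
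\end{enumerate}

Douady \cite{Dou87} conjectured that Siegel disks of non-linear polynomials and rational maps have Brjuno rotation numbers. This was proved by Yoccoz \cite{Yoc95} for quadratic polynomials, and recently by Dudko, Luo and Zhang \cite{DLZ26} for all polynomials. The latter authors ask whether the global properties of a transcendental entire function have the same effect. This is known for $\lambda ze^z$ \cite{Gey01} and for certain other functions with finitely many singular values \cite{Oku05}. For an arbitrary entire function of finite order, the only restriction we are aware of comes from Cremer's classical argument. That argument involves the maximum modulus of $f^{q_j}$, so it applies only when $q_{j+1}$ exceeds a tower of exponentials of height about $q_j$.

Let $\M$ be the class of transcendental meromorphic functions on $\C$ with at most finitely many poles. It contains all transcendental entire functions. Define
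\[
  \tau(\alpha)=\limsup_{j\to\infty}\frac{\log\log q_{j+1}}{\log q_j}\in[0,\infty].
\]
Brjuno numbers have $\tau\le 1$, while on the remaining irrational numbers $\tau$ takes every value in $[1,\infty]$. Our first result answers Q1 for the class $\M$.

\begin{thmA}[Rotation numbers in finite order]
For an irrational number $\alpha$, the following are equivalent:
\begin{enumerate}[\rm (a)]
\item some $f\in\M$ of finite order has a cycle of Siegel disks with rotation number $\alpha$;
\item $\tau(\alpha)<\infty$.
\end{enumerate}
Moreover, if the function in {\rm (a)} has order $\rho$, then $\tau(\alpha)\le\max\{1,2\rho\}$.
\end{thmA}

Nothing is assumed about the singular values, which may be dense in the plane.

We say that $Z$ has the \emph{small cycles property} if every neighborhood of $Z$ contains infinitely many complete periodic orbits. Arnold conjectured that non-linearizable germs always have this property. Yoccoz \cite{Yoc95} proved it for quadratic polynomials, but P\'erez-Marco \cite{PM93} showed that it fails for general germs. In finite order it always holds, which answers Q2.

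\begin{thmB}[Small cycles]
Let $f\in\M$ have finite order. Then every Cremer cycle of $f$ has the small cycles property.
\end{thmB}

Both Theorem~B and the inequality in Theorem~A rest on the following quantitative statement.

\begin{thmC}[Cycles created by near resonances]
Let $f\in\M$ have order $\rho<\infty$, and let $\kappa>\max\{1,2\rho\}$. Let $Z$ be a cycle of period $p$ with multiplier $\lambda=e^{2\pi i\alpha}$, where $\alpha$ is irrational. Then there is $C>0$ with the following property. For every sufficiently large integer $q$ such that
\[
  |\lambda^q-1|\le\exp(-q^\kappa),
\]
the $C/q$-neighborhood of $Z$ contains a cycle, different from $Z$, whose period divides $pq$.
\end{thmC}

The idea is that, in the absence of such a cycle, the grand orbit relation near $Z$ is extremely close to a discrete one. It then carries many almost invariant quadratic differentials. Finite order bounds the number of critical points in a large disk, and a dimension count produces a rational differential $Q$ that is almost invariant under push-forward on that disk. Such a differential must be small wherever $f$ is large, and this contradicts a Denjoy--Carleman--Ahlfors type estimate. The use of invariant polar parts, together with the contraction of the push-forward operator, is due to Epstein \cite{Eps99}, who built on Thurston's work \cite{DH93}. What is added here is an approximate and truncated version of that argument, which tolerates infinitely many singular values, and its combination with potential theory.

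The remaining implication in Theorem~A is given by a construction.

\begin{thmD}[Realization of rotation numbers]
Let $\alpha$ be irrational, and let $\rho$ be a real number with $\rho>\tau(\alpha)$ and $\rho\ge5$. Then there is a transcendental meromorphic function of order $\rho$, with exactly one pole, that has an invariant Siegel disk with rotation number $\alpha$.
\end{thmD}

In particular, the Brjuno condition is not necessary for linearizability in finite order, even with a single pole. For $\tau(\alpha)>1$, the infimum of the orders of functions in $\M$ that realize $\alpha$ lies between $\tau(\alpha)/2$ and $\max\{\tau(\alpha),5\}$.

The proof of Theorem~D is a replacement surgery in the spirit of \cite[Theorem~C]{EFGP24}. In a wandering domain, the dilatation stays bounded because an orbit crosses the gluing annuli at most once. In a rotation domain, orbits remain in the gluing annulus forever. We therefore cut a hole through the annulus, into which all its orbits fall within a time determined by $\alpha$, and we fill the hole at the next step by pushing poles as in Runge's theorem.

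Two points are left open. We do not close the gap between the two bounds on the order. Also, our construction needs its pole, so we do not decide whether an \emph{entire} function of finite order can have a Siegel disk with non-Brjuno rotation number.

\begin{structure}
Section~\ref{sec:prelim} fixes notation and collects the results that we quote. In Section~\ref{sec:coord} we build almost linearizing coordinates, which are used in Section~\ref{sec:qd} to construct the quadratic differential. Section~\ref{sec:proofs} contains the proofs of Theorems~C and~B. The surgery is carried out in Section~\ref{sec:surgery}, where we prove Theorems~D and~A.
\end{structure}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic definitions}
We write $\D_r$ and $\s_r$ for the open disk and the circle of radius $r$ about $0$, and $dA$ for area measure. The \emph{order} of $f\in\M$ is
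\[
  \limsup_{r\to\infty}\frac{\log\log\max_{\s_r}|f|}{\log r}.
\]
The \emph{polar part} of a meromorphic function at a point is the sum of the negative powers in its Laurent series there. If $g$ is univalent, the \emph{push-forward} of a quadratic differential $Q(z)\,dz^2$ is
\[
  g_*\bigl(Q\,dz^2\bigr)=Q(g^{-1}(w))\,\bigl((g^{-1})'(w)\bigr)^2dw^2 .
\]
The letter $C$ denotes positive constants that may change from line to line. In Sections~\ref{sec:coord}--\ref{sec:proofs} they do not depend on $q$.

\subsection{Estimates for functions of finite order}

\begin{lemma}[Good radii]\label{lem:radii}
Let $f\in\M$ have order less than $\rho_1$, and suppose that its poles lie in $\D_{R_*-2}$. For every sufficiently large $R_0$ there is $R\in[R_0,2R_0]$ such that:
\begin{enumerate}[\rm (a)]
\item $|f|$ and $|f'|$ are at most $\exp(R^{\rho_1})$ on $\{R_*-1\le|z|\le R\}$;
\item $f'$ has at most $R^{\rho_1}$ zeros in $\D_R$, counted with multiplicity;
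\item $|f'|\ge\exp(-R^{\rho_1})$ on $\s_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
After multiplication by a polynomial, $f$ and $f'$ become entire functions of order less than $\rho_1$. This gives (a), and (b) follows from Jensen's formula. By the minimum modulus theorem \cite[\S8.7]{Tit39}, (c) holds for all large $R$ outside a set of finite length.
\end{proof}

We use Tsuji's estimate for harmonic measure in the following form.

\begin{thm}[{Tsuji's inequality \cite[p.~116]{Tsu59}}]\label{thm:tsuji}
Let $v\ge0$ be continuous and subharmonic near $\overline{\D_b}$. Let $\theta(t)$ be the angular measure of $\{v>0\}\cap\s_t$, with $\theta(t)=\infty$ if $v>0$ on all of $\s_t$. Then, for $0<|z|<b/4$,
\[
  v(z)\le 5\,\max_{\s_b}v\cdot\exp\Bigl(-\pi\int_{2|z|}^{b/2}\frac{dt}{t\theta(t)}\Bigr).
\]
\end{thm}

\begin{cor}[Subharmonic functions with disjoint supports]\label{cor:two}
Let $0<4r<b$. Let $v_1,v_2\ge0$ be continuous and subharmonic, $v_1$ in $\C$ and $v_2$ near $\{|z|\ge r\}\cup\{\infty\}$, and suppose that $v_1v_2=0$ on $\{r\le|z|\le b\}$. Write $B_i(t)=\max_{\s_t}v_i$ and $I=\log(b/4r)$. If $B_1(r)>0$ and $B_2(b)>0$, then
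\[
  \frac{I}{\log\bigl(5B_1(b)/B_1(r)\bigr)}+\frac{I}{\log\bigl(5B_2(r)/B_2(b)\bigr)}\le2 .
\]
\end{cor}

\begin{proof}
By the maximum principle, each $v_i$ is positive somewhere on $\s_t$ for every $t\in[r,b]$. Hence the corresponding angular measures are positive and satisfy $\theta_1(t)+\theta_2(t)\le2\pi$. Put
\[
  A_i=\pi\int_{2r}^{b/2}\frac{dt}{t\theta_i(t)} .
\]
Theorem~\ref{thm:tsuji}, applied to $v_1(z)$ and to $v_2(1/z)$, shows that $A_1$ and $A_2$ are at most the two denominators in the statement. By the Cauchy--Schwarz inequality, $\pi I^2/A_i\le\int_{2r}^{b/2}\theta_i(t)\,dt/t$. Adding these two inequalities gives $I/A_1+I/A_2\le2$.
\end{proof}

\subsection{Small cycles and quasiconformal maps}

\begin{thm}[{P\'erez-Marco \cite{PM93}; see also \cite[\S11]{Mil06}}]\label{thm:PM}
Suppose that $\alpha$ is irrational and $\sum_j q_j^{-1}\log\log q_{j+1}<\infty$. If a germ $e^{2\pi i\alpha}z+O(z^2)$ is not linearizable, then every neighborhood of $0$ contains infinitely many of its periodic orbits.
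\end{thm}

For quasiconformal maps and invariant Beltrami coefficients we refer to \cite{Ahl06,BF14}. We need one standard estimate. If a $K$-quasiconformal map $\Phi$ of $\CC$ fixes $-1$, $1$ and $\infty$, then the spherical distance satisfies
\begin{equation}\label{eq:teich}
  d_{\CC}(\Phi(z),z)\le C\log K\qquad\text{for all }z\in\CC,
\end{equation}
with an absolute constant $C$. Indeed, $\Phi(z)$ depends holomorphically on the Beltrami coefficient. By the Schwarz lemma, the hyperbolic distance from $z$ to $\Phi(z)$ in $\C\setminus\{\pm1\}$ is therefore at most $\log K$.

\section{Almost linearizing coordinates}\label{sec:coord}

Let $Z=\{z_0,\dots,z_{p-1}\}$ be a cycle with $f(z_i)=z_{i+1}$, where indices are taken modulo $p$. Suppose that its multiplier is $\lambda=e^{2\pi i\alpha}$ with $\alpha$ irrational, and fix $\nu$ with $\nu^p=\lambda$. The following lemma is purely local.

\begin{lemma}[Small cycles or almost linearization]\label{lem:coord}
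There is $C>0$ such that, for every large $q$ with $|\lambda^q-1|\le1/2$, one of the following holds. Here $n=pq$ and $\delta=|\lambda^q-1|^{1/3}$.
\begin{enumerate}[\rm (a)]
\item The $C/q$-neighborhood of $Z$ contains a cycle, different from $Z$, whose period divides $n$.
\item There are disjoint neighborhoods $V_i$ of the points $z_i$, and a function $u$ on $\bigcup_iV_i$ that maps each $V_i$ conformally onto $\D_4$, such that $u(z_i)=0$ and $q/C\le|u'|\le Cq$. Moreover, $f$ maps $V_i\cap\{|u|<3\}$ into $V_{i+1}$, and on this set
\begin{equation}\label{eq:almost}
  |u\circ f-\nu u|\le\delta|u| .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $b_i\ne0$ with $b_{i+1}f'(z_i)=\nu b_i$, and define $\ell(z)=b_i(z-z_i)$ near $z_i$. Then $\ell\circ f=\nu\ell\,(1+O(\ell))$ near $Z$. Write $V(r)=\{|\ell|<r\}$, which for small $r$ is a union of $p$ disjoint disks. If $c>0$ is a small enough constant and $r=c/n$, then induction on $j$ gives
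\begin{equation}\label{eq:tenth}
  |\nu^{-j}\ell\circ f^j-\ell|\le|\ell|/10\qquad\text{on }V(r),\quad 0\le j\le n.
\end{equation}
The function $h=(\ell\circ f^n)/\ell-1$ is holomorphic on $V(r)$, with $|h|<1$ and $h(z_i)=\lambda^q-1\ne0$. A zero of $h$ is a fixed point of $f^n$ outside $Z$ whose orbit lies in $V(2r)$, and this gives (a).

Suppose instead that $h$ has no zeros. Harnack's inequality for $-\log|h|$ then gives $|h|\le\delta$ on $V(r/2)$. Consider the average
\[
  \psi=\frac1n\sum_{j=0}^{n-1}\nu^{-j}\,\ell\circ f^j .
\]
By \eqref{eq:tenth}, $|\psi-\ell|\le|\ell|/10$ on $V(r)$, so $|d\psi/d\ell-1|\le1/5$ on $V(r/2)$. Thus $\psi$ is univalent on each component of $V(r/2)$, and the image of each component contains $\D_{2r/5}$. Since $\nu^n=\lambda^q$, on $V(r/2)$ we have
\[
  |\psi\circ f-\nu\psi|=\frac1n\bigl|\nu^{-n}\ell\circ f^n-\ell\bigr|
  =\frac{|\ell|}{n}\,\bigl|h-(\lambda^q-1)\bigr|\le\frac{2\delta|\ell|}{n}\le\delta|\psi| .
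\]
Now (b) holds with $u=20\psi/r$, where the $V_i$ are the components of $V(r/2)\cap\{|u|<4\}$.
\end{proof}

\section{Almost invariant quadratic differentials}\label{sec:qd}

Throughout this section, $f$, $Z$ and $\kappa$ are as in Theorem~C, and $q$ is a large integer with $|\lambda^q-1|\le\exp(-q^\kappa)$. We assume that alternative (b) of Lemma~\ref{lem:coord} holds, so that $\delta\le\exp(-q^\kappa/3)$. We write $\Delta_t=\{|u|<t\}$ and $\Delta=\Delta_1$.

Choose $\rho_1$ with $\max\{\rho,1/2\}<\rho_1<\kappa/2$. Since $1+(2-1/\rho_1)\rho_1=2\rho_1<\kappa$, we can also choose $\rho_2$ and $s$ with
\begin{equation}\label{eq:parameters}
  \rho_2>\rho_1,\qquad s>2-\frac1{\rho_1}>0,\qquad 1+s\rho_2<\kappa .
\end{equation}
Fix $R_*$ so that $Z$ and the poles of $f$ lie in $\D_{R_*-2}$. These choices do not depend on $q$. Let $R\in[q^s,2q^s]$ be given by Lemma~\ref{lem:radii}, and put
\[
  N=\lceil R^{\rho_2}\rceil,\qquad K=2N,\qquad d=p(Kn+2).
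\]
Then $d\le CNq$, so $d\log q=o(q^\kappa)$ by \eqref{eq:parameters}. Consequently, for every constant $C$ and all large $q$,
\begin{equation}\label{eq:negligible}
  \delta\,q^{Cd}\le1 .
\end{equation}

For $a=(a_1,\dots,a_K)\in\C^K$, define a quadratic differential on $\bigcup_iV_i$ by
\[
  \omega_a=\sum_{j=1}^K a_j\,u^{-jn}\Bigl(\frac{du}{u}\Bigr)^2 .
\]
It would be invariant under $f$ if we had $\delta=0$. Write $\omega_a$ as a function times $dz^2$, and let $Q_a$ be the sum of the polar parts of this function at the points of $Z$. Then $Q_a$ is a rational function that vanishes at $\infty$. Its only poles are the points $z_i$, and they have order at most $Kn+2$. The map $a\mapsto Q_a$ is linear and injective.

\begin{lemma}[Choice of the differential]\label{lem:Q}
There is $a\ne0$ such that $Q=Q_a$ and $M=\max_{\s_{R/2}}|Q|>0$ satisfy:
\begin{enumerate}[\rm (a)]
\item $Q/f'$ has no poles in $\D_R\setminus Z$;
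\item $|Q|\le M$ on $\{|z|\ge R/2\}$, and $\max_{\s_{R/4}}|Q|\ge2^NM$;
\item $|Q|\le Mq^{Cd}$ on $\C\setminus\Delta_{1/2}$, and $|a_j|\le Mq^{Cd}$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:radii}(b), property (a) amounts to at most $R^{\rho_1}\le N$ linear conditions on $a$. Requiring $Q(z)=O(z^{-N})$ at $\infty$ adds $N-1$ more. As $K=2N$, there is a non-zero solution. The maximum principle for $Q$ and for $z^NQ(z)$ gives (b).

For (c), write $Q=\Pi/W$, where $W(z)=\prod_i(z-z_i)^{Kn+2}$ and $\Pi$ is a polynomial. We have $|\Pi|\le MR^d$ on $\s_{R/2}$, and hence on $\D_{R/2}$. Outside $\Delta_{1/2}$ we have $|W|\ge(Cq)^{-d}$. Since $R\le2q^s$, this and (b) give the bound on $Q$. In the coordinate $u$, the numbers $a_j$ are Laurent coefficients of $Q\cdot(dz/du)^2$. Cauchy's estimate on $\{|u|=1/2\}$ therefore gives the bound on $a_j$.
\end{proof}

Let $Y=\D_R\setminus\Delta$, and consider the truncated push-forward
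\[
  Q_*(w)=\sum_{z\in\D_R,\ f(z)=w}\frac{Q(z)}{f'(z)^2},
\]
which is defined for all but finitely many $w$.

\begin{lemma}[Almost invariance]\label{lem:invariance}
For large $q$,
\[
  \int_Y|Q_*-Q|\,dA\le7R^2\exp(R^{\rho_1})\,M .
\]
\end{lemma}

\begin{proof}
Let $w\notin Z\cup f(\s_R)$, and suppose that $w$ is not a critical value of $f|_{\D_R}$. We apply the residue theorem in $\D_R$ to
\[
  \frac{Q(z)}{f'(z)\,(f(z)-w)} .
\]
By Lemma~\ref{lem:Q}(a), this function has poles only at the solutions of $f(z)=w$ and on $Z$. The residues at the former add up to $Q_*(w)$.

To find the residue at $z_i$, let $Q_i(\zeta)\,d\zeta^2$ be the push-forward of $Q\,dz^2$ under the germ of $f$ at $z_i$. After the substitution $\zeta=f(z)$, we need the residue of $Q_i(\zeta)/(\zeta-w)$ at $z_{i+1}$. This is minus the value at $w$ of the polar part of $Q_i$. Let $Q^\sharp$ be the sum of these polar parts over all $i$. Then
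\[
  Q_*(w)=Q^\sharp(w)+E(w),\qquad
  E(w)=\frac1{2\pi i}\int_{\s_R}\frac{Q(z)\,dz}{f'(z)\,(f(z)-w)} .
\]

We first estimate $E$. For every $\zeta\in\C$ we have $\int_{\D_R}dA(w)/|\zeta-w|\le2\pi R$. Together with Lemmas~\ref{lem:radii}(c) and~\ref{lem:Q}(b), this gives
\begin{equation}\label{eq:E}
  \int_Y|E|\,dA\le2\pi R^2\exp(R^{\rho_1})\,M .
\end{equation}

Next we compare $Q^\sharp$ with $Q$. The difference $Q\,dz^2-\omega_a$ is holomorphic near $Z$, and so is its local push-forward. Hence $Q^\sharp-Q$ is the sum of the polar parts of the function $H$ defined on $\Delta_2$ by
\[
  H\,dz^2=f_*\omega_a-\omega_a ,
\]
where we push forward from each $V_i$ to $V_{i+1}$. Let $g$ be one of these maps, written in the coordinate $u$. By \eqref{eq:almost}, on the unit disk we have
\[
  g^{-1}(u)=\nu^{-1}u\,(1+O(\delta))\qquad\text{and}\qquad(g^{-1})'(u)=\nu^{-1}(1+O(\delta)).
\]
Also $\nu^{jn}=\lambda^{jq}=1+O(j\delta)$. Since $Kn\delta$ is small by \eqref{eq:negligible}, it follows that
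\[
  g_*\bigl(u^{-jn-2}du^2\bigr)=\bigl(1+O(Kn\delta)\bigr)\,u^{-jn-2}du^2,\qquad 1\le j\le K .
\]
By Lemma~\ref{lem:Q}(c) and the bounds on $u'$, we obtain $|H|\le\delta Mq^{Cd}$ on $\partial\Delta_{1/2}$. For $w\notin\Delta$,
\[
  Q^\sharp(w)-Q(w)=\frac1{2\pi i}\int_{\partial\Delta_{1/2}}\frac{H(\zeta)\,d\zeta}{w-\zeta},
\]
and here $|w-\zeta|\ge1/(Cq)$. Therefore $\int_Y|Q^\sharp-Q|\,dA\le\delta Mq^{Cd}\le M$, by \eqref{eq:negligible}. Combining this with \eqref{eq:E} proves the lemma.
\end{proof}

Pushing forward cannot increase mass. Since $Q$ is almost invariant, very little of its mass can be carried out of $Y$ by $f$.

\begin{prop}[$Q$ is small where $f$ is large]\label{prop:small}
For large $q$, we have $|Q(z)|\le M\exp(4R^{\rho_1})$ whenever $|z|\ge R_*$ and $|f(z)|\ge2R$.
\end{prop}

\begin{proof}
Let $X=\{z\in Y:|f(z)|\ge R\}$. By \eqref{eq:almost}, $f(\Delta_{1-\delta})\subset\Delta$. Hence
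\[
  \D_R\cap f^{-1}(Y)\subset(Y\setminus X)\cup(\Delta\setminus\Delta_{1-\delta}).
\]
The set $\Delta\setminus\Delta_{1-\delta}$ has area at most $C\delta$. By Lemma~\ref{lem:Q}(c) and \eqref{eq:negligible}, the integral of $|Q|$ over it is at most $M$. The triangle inequality and a change of variables now give
\[
  \int_Y|Q_*|\,dA\le\int_{\D_R\cap f^{-1}(Y)}|Q|\,dA\le\int_Y|Q|\,dA-\int_X|Q|\,dA+M .
\]
By Lemma~\ref{lem:invariance}, it follows that
\[
  \int_X|Q|\,dA\le8R^2\exp(R^{\rho_1})\,M\le\exp(2R^{\rho_1})\,M .
\]

Let $z$ be as in the statement. By Lemma~\ref{lem:Q}(b), we may assume that $|z|\le R/2$. By Lemma~\ref{lem:radii}(a), the disk of radius $\exp(-R^{\rho_1})$ about $z$ is contained in $X$. The claim follows from the sub-mean value property of $|Q|$ on this disk.
\end{proof}

\section{Near resonances and small cycles}\label{sec:proofs}

The function $|Q|$ decreases quickly between $\s_{R/4}$ and $\s_{R/2}$, and it is small along a set that crosses all circles between the radii $R^{o(1)}$ and $R$. We show that these two properties are incompatible with the bound on its degree.

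\begin{proof}[Proof of Theorem~C]
Suppose that the statement fails, with $C$ the constant of Lemma~\ref{lem:coord}. Then there are arbitrarily large $q$ for which the assumptions of Section~\ref{sec:qd} hold. We use the notation of that section, and let $q\to\infty$ through these values.

For $|z|\ge R_*$, define
\[
  v_1=\log^+\frac{|f|}{2R},\qquad v_2=\log^+\frac{|Q|}{M\exp(4R^{\rho_1})} .
\]
For large $q$, the function $v_1$ vanishes near $\s_{R_*}$, so it extends by zero to a subharmonic function on $\C$. The function $v_2$ is subharmonic on $\{|z|>R_*\}\cup\{\infty\}$. By Proposition~\ref{prop:small}, $v_1v_2=0$.

Choose $r>R_*$ with $\max_{\s_r}|f|=2eR$. Since $f$ is transcendental and has finitely many poles, its maximum modulus grows faster than any power. Hence $\log r=o(\log R)$. We apply Corollary~\ref{cor:two} with $b=R/4$, so that $I=(1+o(1))\log R$. By the choice of $r$ and Lemma~\ref{lem:radii}(a),
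\[
  B_1(r)=1,\qquad B_1(b)\le R^{\rho_1}.
\]
By Lemma~\ref{lem:Q}(b) and (c), and because $\rho_2>\rho_1$,
\[
  B_2(b)\ge N\log2-4R^{\rho_1}\ge N/2,\qquad B_2(r)\le Cd\log q\le CNq\log q .
\]
The corollary now gives
\[
  \frac{(1+o(1))\log R}{\rho_1\log R+\log5}+\frac{(1+o(1))\log R}{\log(Cq\log q)}\le2 .
\]
As $\log R=(s+o(1))\log q$, we obtain $1/\rho_1+s\le2$ in the limit. This contradicts \eqref{eq:parameters}.
\end{proof}

\begin{cor}[Small cycles for Liouville rotation numbers]\label{cor:tau}
Let $f\in\M$ have order $\rho<\infty$, and let $Z$ be a cycle with multiplier $e^{2\pi i\alpha}$, where $\alpha$ is irrational. If $\tau(\alpha)>\max\{1,2\rho\}$, then $Z$ has the small cycles property. In particular, $Z$ is a Cremer cycle.
\end{cor}

\begin{proof}
Choose $\kappa$ with $\max\{1,2\rho\}<\kappa<\tau(\alpha)$. Since $|\lambda^{q_j}-1|\le2\pi/q_{j+1}$, we have $|\lambda^{q_j}-1|\le\exp(-q_j^\kappa)$ for infinitely many $j$. By Theorem~C, every neighborhood of $Z$ contains another cycle, and hence infinitely many. A Siegel disk contains no periodic point other than its center.
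\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $Z$ be a Cremer cycle of period $p$ with multiplier $e^{2\pi i\alpha}$. If $\tau(\alpha)=\infty$, we apply Corollary~\ref{cor:tau}. Otherwise $\log\log q_{j+1}\le C\log q_j$ for large $j$. The denominators grow at least exponentially, so $\sum_jq_j^{-1}\log\log q_{j+1}<\infty$. Theorem~\ref{thm:PM} then applies to the germ of $f^p$ at a point of $Z$, and its small cycles give small cycles of $f$.
\end{proof}

\section{Surgery in a rotation domain}\label{sec:surgery}

Fix $\alpha$ and $\rho$ as in Theorem~D, and let $\lambda=e^{2\pi i\alpha}$. In this section, constants depend only on $\alpha$ and $\rho$.

\subsection{The model}
The involution $m(z)=(z+1)/(z-1)$ is an isometry of the spherical metric. It maps the left half-plane onto the unit disk, with $m(-1)=0$, $m(\infty)=1$ and $m(1)=\infty$. Our model is the M\"obius map
\[
  L(z)=m(\lambda\,m(z)).
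\]
It rotates the left half-plane about $-1$, and its pole $y=m(\lambda^{-1})$ lies on the imaginary axis. For $t>1$, let
\[
  H_t=\{z\in\CC:|m(z)|\le m(t)\}.
\]
This is the complement of the open disk with diameter $(1/t,t)$. The sets $H_t$ are invariant under $L$, and they decrease to the closed left half-plane as $t\to\infty$.

Let $T_0$ be large, and put
\[
  T_n=2^nT_0,\qquad k_n=\lceil T_n^\rho\rceil,\qquad\eps_n=e^{-k_n/10}.
\]
Since $\rho\ge5$, we have $k_{n+1}\ge31k_n$. All estimates below hold for every $n\ge0$ once $T_0$ is sufficiently large.

\begin{prop}[The approximating maps]\label{prop:step}
There are functions $F_n$ and quasiconformal maps $\Phi_n$ of $\CC$, fixing $-1$, $1$ and $\infty$, with the following properties for all $n\ge0$. Here $\phi_0=\mathrm{id}$ and $\phi_n=\Phi_{n-1}\circ\dots\circ\Phi_0$.
\begin{enumerate}[\rm (a)]
\item $F_n$ is meromorphic near $\{|z-T_n|\ge0.6\,T_n\}\cup\{\infty\}$, and its only pole there is a simple pole at $y_n=\phi_n(y)$.
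\item $\phi_n$ is conformal near $H_{2T_n}$, and $F_n\circ\phi_n=\phi_n\circ L$ on $H_{2T_n}$.
\item $|F_n|\le e^{k_n/15}$ on the circle $\{|z-T_n|=0.6\,T_n\}$.
\item $\Phi_n$ is $(1+\eps_n)$-quasiconformal, and $|\Phi_n(z)-z|\le\eps_n(1+|z|)$ on $\C$.
\item $|F_n|\le e^{k_n}$ on $\s_{T_n/5}$.
\item The map $G_n=\Phi_n^{-1}\circ F_{n+1}\circ\Phi_n$ satisfies $|G_n-F_n|\le\eps_n$ on $\overline{\D_{T_n/4}}\setminus\{y_n\}$, and $|G_n(0.45\,T_n)|\ge(12/11)^{k_n}$.
\end{enumerate}
\end{prop}

\begin{proof}
We start with $F_0=L$, which satisfies (a)--(c). Suppose that (a)--(c) hold for $n$, and that (d) holds for all smaller indices. We prove (d)--(f) for $n$ and (a)--(c) for $n+1$. We drop the index $n$ from $F_n$, $\phi_n$, $T_n$ and $k_n$.

By (d) for the smaller indices,
\begin{equation}\label{eq:close}
  |\phi(z)-z|\le10^{-3}(1+|z|)\qquad\text{on }\C .
\end{equation}
In particular $|y_n|\le T/100$, and
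\begin{equation}\label{eq:inclusions}
\begin{gathered}
  \phi(H_{2T})\subset\{|z-T|>3T/4\},\qquad\phi(H_{4T})\subset\{|z-2T|>3T/2\},\\
  \{|z|>4T\}\subset\phi(\operatorname{int}H_{3T}).
\end{gathered}
\end{equation}
Here and below, the exterior of a disk includes $\infty$.

\smallskip\noindent\emph{Step 1: Filling the old hole.}
Let $S=e^{k/15}$, and let $\sum_{j\in\mathbb Z}c_j(z-T)^{-j}$ be the Laurent series of $F$ near the circle in (c). Then $|c_j|\le S(0.6\,T)^j$ for all $j$. Write
\[
  F=F^++F^-,\qquad F^-(z)=\sum_{j\ge1}c_j(z-T)^{-j}.
\]
The function $F^+$ extends holomorphically to the inside of the circle, so it is a rational function whose only pole is a simple pole at $y_n$. It is bounded by $6S$ on $\{|z-T|\le T/2\}$. Since $(z-y_n)F^+(z)$ is affine, it follows that $|F^+|\le CS$ for $|z|\ge T/10$. Also $|F^-|\le4S$ for $|z-T|\ge3T/4$. These two bounds prove (e).

Define the rational function
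\[
  P(z)=F^+(z)+\sum_{j=1}^kc_j(z-T)^{-j}\pm\Bigl(\frac{0.6\,T}{z-T}\Bigr)^k .
\]
Its poles lie in $\{y_n,T\}$. At $z=0.45\,T$ the last term has modulus $(12/11)^k$, so we can choose the sign in such a way that
\begin{equation}\label{eq:large}
  |P(0.45\,T)|\ge(12/11)^k .
\end{equation}
Put $\delta=e^{-0.15k}$. The bounds on $c_j$ and on $F^+$ give
\begin{align}
  |P-F|&\le5S\,(0.8)^k\le\delta&&\text{for }|z-T|\ge3T/4,\label{eq:PF}\\
  |P|&\le CS+(k+1)S\,(3.6)^k\le e^{1.5k}&&\text{for }|z-T|\ge T/6,\ |z|\ge T/10.\label{eq:Pbound}
\end{align}

\smallskip\noindent\emph{Step 2: Replacing the dynamics of $P$.}
We use $w=\beta(z)=m(\phi^{-1}(z))$ as a coordinate on $\phi(H_{2T})$. In this coordinate, $F$ is the rotation $w\mapsto\lambda w$. Let $\chi\colon\C\to[0,1]$ be a smooth function that vanishes for $|w|\le m(3T)$, equals $1$ for $|w|\ge m(2.5\,T)$, and satisfies $|\nabla\chi|\le CT$. Define $G\colon\CC\to\CC$ by
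\[
  G=\begin{cases}
  F+(\chi\circ\beta)\,(P-F)&\text{on }\phi(H_{2T}),\\
  P&\text{elsewhere.}
  \end{cases}
\]
Then $G=F$ on $\phi(H_{3T})$, and $G$ is meromorphic outside the annulus
\[
  A=\beta^{-1}\bigl(\{m(3T)\le|w|\le m(2.5\,T)\}\bigr).
\]
We claim that $\widehat G=\beta\circ G\circ\beta^{-1}$ satisfies
\begin{equation}\label{eq:C1}
  \|\widehat G(w)-\lambda w\|_{C^1}\le T^C\delta\qquad\text{on }\{|w|\le m(2.3\,T)\}.
\end{equation}

To see this, note that $m\circ\phi\circ m$ is holomorphic and univalent on $\{|w|<m(2T)\}$ and fixes $0$ and $1$. The radii $m(2T)$, $m(2.1\,T)$, $m(2.2\,T)$, $m(2.3\,T)$ and $1$ differ from each other by amounts comparable to $1/T$. By Koebe's theorems, the spherical distance from $\phi(H_{2.2T})$ to the complement of $\phi(H_{2.1T})$ is therefore at least $T^{-C}$. Consequently, with a larger $C$, the function
\[
  t_\sigma(w)=\beta\bigl(\beta^{-1}(w)+\sigma\bigr)
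\]
is holomorphic in $(\sigma,w)$ and bounded by $2$ for $|\sigma|<T^{-C}$ and $|w|<m(2.2\,T)$. Moreover $t_0(w)=w$. The function $g=(P-F)\circ\beta^{-1}$ is holomorphic on $\{|w|<m(2T)\}$, and $|g|\le\delta$ by \eqref{eq:inclusions} and \eqref{eq:PF}. Since
\[
  \widehat G(w)=t_{\chi(w)g(w)}(\lambda w),
\]
the claim follows from Cauchy's estimates. In particular, $G$ is quasiregular, with dilatation at most $1+T^C\delta$.

\smallskip\noindent\emph{Step 3: Cutting a new hole.}
Let
\[
  \Omega=\{|z-2T|>1.1\,T\},
\]
and let $q$ be the smallest denominator $q_j$ with $q_j\ge10^5T$. Choose $\tau'$ with $\tau(\alpha)<\tau'<\rho$. The preceding denominator is less than $10^5T$, so
\begin{equation}\label{eq:q}
  \log q\le(10^5T)^{\tau'}=o(k).
\end{equation}
This is the only place where the arithmetic of $\alpha$ is used. We claim that for every $z\in A$ there is $j<q$ with $G^j(z)\notin\Omega$.

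Let $w=\beta(z)$, so that $|w|=m(t)$ for some $t\in[2.5\,T,3T]$. By \eqref{eq:C1}, \eqref{eq:q} and induction on $j$,
\[
  |\widehat G^j(w)-\lambda^jw|\le qT^C\delta\le e^{-0.14k}\qquad\text{for }0\le j\le q .
\]
Every point of the unit circle is within distance $4\pi/q$ of one of $1,\lambda,\dots,\lambda^{q-1}$. Hence there is $j<q$ such that $w'=\widehat G^j(w)$ satisfies $|w'-m(t)|\le10^{-3}/T$. From the identity $1/(m(w')-1)=(w'-1)/2$, we get $|m(w')-t|\le T/100$. By \eqref{eq:close}, the point $G^j(z)=\phi(m(w'))$ lies within distance $1.1\,T$ of $2T$. This proves the claim.

\smallskip\noindent\emph{Step 4: Straightening.}
We define an invariant Beltrami coefficient as in Shishikura's surgery principle \cite{Shi87}. If $j\ge0$ is the first time at which $G^j(z)\notin\Omega$, let $\mu(z)$ be the Beltrami coefficient of $G^j$ at $z$. If there is no such time, let $\mu(z)=0$.

By Step~3, an orbit that never leaves $\Omega$ never meets $A$. Hence $G^*\mu=\mu$ almost everywhere on $\Omega$. Again by Step~3, any orbit meets $A$ at most $q$ times before it leaves $\Omega$. The dilatation of $\mu$ is thus at most
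\[
  (1+T^C\delta)^q\le1+e^{-0.14k}.
\]
Finally, $\mu=0$ on $\phi(\operatorname{int}H_{3T})$, because this set is invariant under $G$ and $G$ is meromorphic on it.

Let $\Phi_n$ be the quasiconformal map with Beltrami coefficient $\mu$ that fixes $-1$, $1$ and $\infty$. By \eqref{eq:teich},
\[
  |\Phi_n(z)-z|\le CT^2e^{-0.14k}\le\eps_n\qquad\text{for }|z|\le10T .
\]
By \eqref{eq:inclusions}, the function $(\Phi_n(z)-z)/z$ is holomorphic on $\{|z|>4T\}$, including at $\infty$. The maximum principle now gives (d).

\smallskip\noindent\emph{Step 5: The new map.}
Put $F_{n+1}=\Phi_n\circ G\circ\Phi_n^{-1}$. This map is meromorphic on $\Phi_n(\Omega)$, which contains $\{|z-2T|\ge1.2\,T\}$ by (d). Since $T\notin\Omega$, the only pole of $G$ in $\Omega$ is $y_n$, and $G$ is injective near it. This proves (a) for $n+1$.

The map $\phi_{n+1}=\Phi_n\circ\phi$ is conformal on $\operatorname{int}H_{3T}$. By \eqref{eq:inclusions}, we have $\phi(H_{4T})\subset\Omega$, and $G=F$ on $\phi(H_{4T})$. This gives (b) for $n+1$.

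If $|\Phi_n(z)-2T|=1.2\,T$, then $|z-T|\ge T/6$ and $|z|\ge T/10$. Since $|G-P|\le\delta$ everywhere, \eqref{eq:Pbound} and (d) yield
\[
  |F_{n+1}(\Phi_n(z))|\le e^{2k}\le e^{k_{n+1}/15},
\]
which is (c) for $n+1$.

Finally, $G_n=G$. We have $|G-F|\le\delta$ on $\{|z-T|\ge3T/4\}$, and $G=P$ at $0.45\,T$ by \eqref{eq:inclusions}. So (f) follows from \eqref{eq:large}.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~D]
By Proposition~\ref{prop:step}(d), the maps $\phi_n$ converge locally uniformly to a quasiconformal map $\phi$. By (b), $\phi$ is conformal on the left half-plane. For $j\ge n$, let $\theta_{n,j}=\phi_j\circ\phi_n^{-1}$. These maps also satisfy the estimate \eqref{eq:close}. Hence, if $|z|\le0.24\,T_n$, then $|\theta_{n,j}(z)|\le T_j/4$ for all $j\ge n$. Applying (d) and (f) repeatedly, we obtain
\begin{equation}\label{eq:stable}
  \frac12\le\frac{1+|F_j(\theta_{n,j}(z))|}{1+|F_n(z)|}\le2
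  \qquad\text{for }|z|\le0.24\,T_n,\ z\ne y_n,\ j\ge n .
\end{equation}

The curve $\theta_{n,j}(\s_{T_n/5})$ lies in $\D_{T_n/4}$ and surrounds $\D_{T_n/6}$. By (a), (e), \eqref{eq:stable} and the maximum principle,
\[
  |(z-y_j)F_j(z)|\le CT_ne^{k_n}\qquad\text{for }|z|\le T_n/6,\ j\ge n .
\]
So a subsequence of the functions $(z-y_j)F_j(z)$ converges locally uniformly to an entire function of order at most $\rho$. Along this subsequence, $F_j$ converges on $\C\setminus\{\phi(y)\}$ to a meromorphic function $f$ of order at most $\rho$, whose only possible pole is $\phi(y)$.

By (b), we have $f\circ\phi=\phi\circ L$ on the left half-plane. Thus $-1$ is the center of an invariant Siegel disk of $f$ with rotation number $\alpha$. Letting $z\to y$ in this relation shows that $\phi(y)$ is indeed a pole.

It remains to bound the order from below. The point $z=\Phi_n(0.45\,T_n)$ satisfies $|z|\le0.24\,T_{n+1}$. By (d) and (f), we have $1+|F_{n+1}(z)|\ge\frac12(12/11)^{k_n}$. By \eqref{eq:stable}, the point $\zeta_n=\phi(\phi_{n+1}^{-1}(z))$ therefore satisfies
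\[
  1+|f(\zeta_n)|\ge\tfrac14(12/11)^{k_n},\qquad 0.4\,T_n\le|\zeta_n|\le0.5\,T_n .
\]
Hence $f$ is transcendental, and its order is exactly $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
If $f\in\M$ has order $\rho<\infty$ and a cycle of Siegel disks with rotation number $\alpha$, then $\tau(\alpha)\le\max\{1,2\rho\}$ by Corollary~\ref{cor:tau}. In particular, (a) implies (b). Conversely, (b) implies (a) by Theorem~D.
\end{proof}

\begin{remark}
The growth hypothesis cannot be removed from Theorem~A. For an arbitrary irrational $\alpha$, we can choose the sequence $(k_n)$ to grow so quickly that $\log q=o(k)$ still holds in \eqref{eq:q}. The construction then gives a function in $\M$ with a Siegel disk of rotation number $\alpha$. By Corollary~\ref{cor:tau}, this function has infinite order when $\tau(\alpha)=\infty$.
\end{remark}

\end{document}
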